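\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eproof}{\mbox{\ }\hfill $\Box$ \par \vskip 10pt}
\newcommand{\Op}{{\rm Op}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}\,}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\begin{document}

\title{Optimal dispersive estimates for the wave and Schr\"odinger equations with metrics of minimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} We determine how smooth a metric must be for the wave group to satisfy the free $L^1\to L^\infty$ estimate for short times. In every dimension $n\ge2$ the exact H\"older exponent is $\max\{2,\frac{n-1}{2}\}$, end point included. In particular, $C^{1,1}$ regularity suffices if and only if $n\le5$. For exponents between $2$ and $\frac{n-1}2$ we find the exact loss. For the semi-classical Schr\"odinger group in dimensions $n\ge4$ the exact exponent is $\frac{n+1}{2}$.

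\section{Introduction and statement of results}

Let $n\ge2$ and $\varphi\in C_0^\infty((0,+\infty))$. For $2\le p\le\infty$ put $1/p+1/p'=1$ and $\alpha=1-2/p$. The operator $G=-\Delta$ on ${\bf R}^n$ satisfies, for $0<h\le1$ and $t\neq0$,
$$\big\|e^{it\sqrt{G}}\varphi(h\sqrt{G})\big\|_{L^{p'}\to L^p}\le Ch^{-\frac{\alpha(n+1)}{2}}|t|^{-\frac{\alpha(n-1)}{2}},\eqno{(1.1)}$$
$$\big\|e^{ithG}\varphi(h\sqrt{G})\big\|_{L^1\to L^\infty}\le C(h|t|)^{-\frac n2}.\eqno{(1.2)}$$
We ask how much regularity a perturbation of $-\Delta$ needs for these bounds to survive.

For potentials this question has received much attention. Vodev \cite{V} proved wave estimates with a loss of derivatives for bounded decaying potentials. Goldberg and Visan \cite{GV} showed that the Schr\"odinger estimate can fail for potentials with fewer than $\frac{n-3}{2}$ derivatives. Optimal estimates with $\frac{n-3}2$ derivatives were obtained by Erdo\u gan and Green \cite{EG} for the Schr\"odinger group when $n=5,7$, and by Cardoso and Vodev \cite{CV} for the wave group when $4\le n\le7$. These proofs rest on the Born series, in which each new term gains a power of $h$.

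Here we treat perturbations of the principal part, for which that series is not available. For smooth metrics, (1.1) and (1.2) hold for short times \cite{K}, \cite{BGT}. The restriction on the time is needed because geodesics may refocus. For rough metrics, Smith \cite{S} ($n=2,3$) and Tataru \cite{T} (all $n$) proved Strichartz estimates assuming two bounded derivatives. See also \cite{CS} for metrics of bounded curvature and \cite{HR} for $L^p\to L^p$ bounds. The pointwise decay used in \cite{S}, \cite{T}, \cite{CS} concerns a parametrix built from a regularized metric, and the error is removed by Duhamel's formula in $L^1_tL^2_x$. This step preserves Strichartz estimates but not (1.1). To our knowledge, the regularity needed for the group itself to satisfy (1.1) or (1.2) was not known.

If $s=j+\nu$ with $j$ an integer and $0<\nu\le1$, let ${\cal C}^s$ be the space of functions on ${\bf R}^n$ with bounded derivatives up to order $j$, those of order $j$ being uniformly H\"older of exponent $\nu$. Thus ${\cal C}^2=C^{1,1}$. With $D=-i\nabla$, consider the self-adjoint operator
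$$G=\mu^{-1}(D+b)\cdot\mu g(D+b)\quad\mbox{on }L^2(\mu\,dx),$$
where $g$ is a real symmetric uniformly positive matrix, $\inf\mu>0$, $b$ is a real vector field, and
$$g,\mu\in{\cal C}^s,\quad b\in{\cal C}^{s-1},\quad s\ge2.\eqno{(1.3)}$$
This class contains the Laplace--Beltrami, acoustic and magnetic operators.

\begin{Theorem} Let $n\ge2$ and assume (1.3). There is $t_0>0$, depending only on $n$, $\|g\|_{{\cal C}^2}$ and $\|g^{-1}\|_{L^\infty}$, such that for $0<|t|\le t_0$ and $0<h\le1$,
$$\big\|e^{it\sqrt{G}}\varphi(h\sqrt{G})\big\|_{L^1\to L^\infty}\le Ch^{-\frac{n+1}{2}}|t|^{-\frac{n-1}{2}}+Ch^{s-n}.\eqno{(1.4)}$$
In particular, (1.1) with $p=\infty$ holds for these $t$ whenever $s\ge\max\{2,\frac{n-1}{2}\}$. For $p<\infty$ it holds if $s\ge1+\frac{\alpha(n-3)}{2}$, with strict inequality when $s=2$.
\end{Theorem}

\begin{Theorem} Let $n\ge4$ and assume (1.3) with $s\ge\frac{n+1}{2}$. Then there is $t_1>0$ such that (1.2) holds for $0<|t|\le t_1$ and $0<h\le1$.
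\end{Theorem}

\begin{Theorem} Let $n\ge2$, $s\ge2$, $\varphi\not\equiv0$. There exist a compactly supported $q\in{\cal C}^s$ of arbitrarily small norm, $c>0$, and positive sequences $t_j\to0$, $\tau_j\sim t_j$, $h_j\le t_j^j$, such that the Laplace--Beltrami operator $G$ of $(1+q)dx^2$ satisfies
$$\big\|e^{-i\tau_j\sqrt{G}}\varphi(h_j\sqrt{G})\big\|_{L^1\to L^\infty}\ge ch_j^{s-n},\qquad
\big\|e^{-it_jh_jG}\varphi(h_j\sqrt{G})\big\|_{L^1\to L^\infty}\ge ct_j^{\frac12}h_j^{s-n-\frac12}.$$
\end{Theorem}

\noindent
{\bf Remark.} By Theorem 1.3 the last term in (1.4) is sharp. It also shows that, on every time interval around $0$, (1.1) with $p=\infty$ can fail if $s<\frac{n-1}2$, and (1.2) can fail if $s<\frac{n+1}2$. For $s<2$ even the Strichartz estimates fail \cite{SS}, \cite{ST}. So the two exponents in the abstract cannot be lowered. We do not claim that the condition for $p<\infty$ is necessary. By finite speed of propagation, Theorems 1.1 and 1.2 also hold on closed manifolds.\\

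Following \cite{S}, we regularize $g$ at frequency $h^{-1/2}$. The part of $g$ at frequency $Nh^{-1/2}$ is then a perturbation of norm $O(N^{-2})$ which deflects waves by an angle $Nh^{1/2}$. Its contribution to the kernel is a space-time integral of the product of a diverging and a converging wave. Localization in phase space alone bounds this contribution by $N^{n-3}$ times the free bound, which is not enough. We gain a further factor $N^{-2}$ because both waves live mostly on thin shells that cross transversally. Since the waves have themselves been scattered many times, we measure the crossing by the energy flux of each wave through the shell of the other. The case $n=5$, $s=2$, where all $N$ contribute at the same order, requires two more gains (see (4.14) and Proposition 4.4).

Some of the tools are borrowed. The flux identity is Alinhac's ghost weight estimate \cite{A}. Flux and transversality were used for bilinear estimates in \cite{KRT}, and localization at many angular scales was used for rough metrics in \cite{KST}. The example in Theorem 1.3 adapts the idea of \cite{GV}.

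\section{Reduction to kernel estimates}

We write $\sigma=\frac{n-1}{2}$, $\ad_AB=[A,B]$, and $\Op(a)=a^w(z,hD)$ for the Weyl quantization. The letters $N,M,M',J,T$ denote powers of $2$, and $k$ is an arbitrarily large integer. Norms without a subscript refer to $L^2({\bf R}^n)$.

The heat kernel of $G$ has Gaussian upper bounds, so (see \cite{O})
$$\|\varphi(h\sqrt G)\|_{L^{p_1}\to L^{p_2}}\lesssim h^{-n(1/p_1-1/p_2)},\quad1\le p_1\le p_2\le\infty.\eqno{(2.1)}$$
This proves Theorems 1.1 and 1.2 for $|t|\lesssim h$. Taking adjoints, it remains to study $e^{-it\sqrt G}$ and $e^{-ithG}$ for $t\gg h$. After conjugation by $\mu^{1/2}$,
$$G=D\cdot gD+c\cdot D+D\cdot\bar c+V\quad\mbox{on }L^2(dz),\qquad c,V\in{\cal C}^{s-1}.$$
The dilation $z\to tz$ makes the time equal to $1$ and replaces $h$ by $h/t\ll1$. We keep the same notation for the dilated objects and put $\varepsilon=t^s$. Then $|\nabla g|+|\nabla^2g|\lesssim t_0$. The Littlewood--Paley pieces at frequency $\nu$ are $O(\varepsilon\nu^{-s})$ for $g$, and $O(\varepsilon\nu^{1-s})$ for $c$ and $V$.

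For $\nu=Nh^{-1/2}$, $N\ge1$, define $G_\nu$ by smoothly truncating the coefficients at frequency $\nu$. Let $g_0$ be $g$ truncated at $h^{-1/2}$, and $|\xi|^2_{g_0}=\xi\cdot g_0\xi$. Then
$$|g-g_0|\lesssim h,\qquad|\partial^\beta g_0|\lesssim h^{-(|\beta|-2)_+/2}.\eqno{(2.2)}$$
For $F\in C_0^\infty((0,+\infty))$ and $N\ge2$ we have
$$\big\|\ad_{z/h}^\beta\ad_{D/\nu}^{\beta'}\big(F(h^2G_\nu)-F(h^2G_{\nu/2})\big)\big\|\lesssim\varepsilon\nu^{-s}(1+h\nu).\eqno{(2.3)}$$
This follows from the Helffer--Sj\"ostrand formula and the resolvent identity. Indeed, for bounded $\zeta$ the resolvents are $O(|{\rm Im}\,\zeta|^{-1})$ from $H_h^{-1}$ to $H_h^1$ (semi-classical Sobolev spaces). As maps from $H_h^1$ to $H_h^{-1}$, the iterated commutators of $h^2G_\nu$ and $h^2G_{\nu/2}$ are $O(1)$, and those of their difference are $O(\varepsilon\nu^{-s}(1+h\nu))$.

In the variable $h^{-1/2}z$, the operator $h^2G_{h^{-1/2}}$ is a standard semi-classical operator with parameter $h^{1/2}$ and zero subprincipal symbol. The functional calculus \cite[Chapter 8]{DS} gives
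$$F(h^2G_{h^{-1/2}})=\Op\big(F(|\xi|_{g_0}^2)+ha_1\big),\qquad|\partial_z^\beta\partial_\xi^{\beta'}a_1|\lesssim h^{-|\beta|/2},\eqno{(2.4)}$$
and this symbol is $O(h^\infty)$ for $\xi$ outside a fixed annulus.

Take $\widetilde\varphi\in C_0^\infty((0,+\infty))$ equal to $1$ on $\supp\varphi$. Take real radial $\psi_0,\psi\in C_0^\infty({\bf R}^n\setminus0)$ with $\psi_0=1$ on a large annulus and $\psi=1$ on $\supp\psi_0$. By (2.3) and (2.4),
$$\|(1-\psi_0(hD))\widetilde\varphi(h\sqrt G)\|\lesssim\varepsilon h^{s/2}+h^k.$$
Let ${\cal I}\subset(0,+\infty)$ be a compact interval containing $|\xi|_{g_0(z)}$ for all $z$ and all $\xi\in\supp\psi$. Choose $\psi_1,\psi_2\in C_0^\infty({\bf R}^n\setminus0)$ with $\psi_1=1$ near all $\xi$ such that $|\xi|_{g_0(z)}\in{\cal I}$ for some $z$, and $\psi_2=1$ near $\supp\psi_1$. Fix a real $F$ with $F(\lambda^2)=\lambda$ on an interval containing $\supp\widetilde\varphi$, so large that
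$$a:=F(|\xi|_{g_0}^2)=|\xi|_{g_0}\quad\mbox{for $\xi$ near }\supp\psi_2.$$
Put $A=h^{-1}F(h^2G)$ and $A_0=h^{-1}\Op(a)$. Since $e^{-iA}$ commutes with functions of $G$ and $1-\psi=(1-\psi_0)(1-\psi)(1-\psi_0)$, the last bound can be used twice in each error term. With (2.1) we get
$$e^{-i\sqrt G}\varphi(h\sqrt G)=\widetilde\varphi(h\sqrt G)\,\psi(hD)e^{-iA}\psi(hD)\,\varphi(h\sqrt G)+O_{L^{p'}\to L^p}\big(h^{-n\alpha}(\varepsilon h^s+h^k)\big).\eqno{(2.5)}$$

We say that an operator $W$ has {\it size} $\kappa$ if $\|\ad_{z/h}^\beta W\|\le C_\beta\kappa$ for all $\beta$. It then has norm $O(\kappa)$ on $L^2$ with any weight $\rho$ such that $\rho(z)\lesssim\rho(z')\langle(z-z')/h\rangle^l$ for some $l$.

Conjugate $A-A_0$ by translations and average against Littlewood--Paley kernels at the frequencies $Nh^{-1/2}$. This gives self-adjoint operators $W_N$ with $A-A_0=\sum_{N\ge1}W_N$. The operator $W_N$ shifts $hD$ by at most $2Nh^{1/2}$, and by at least $Nh^{1/2}/2$ if $N\ge2$. Fix $N_0\sim h^{-1/2}$ such that $\psi_2=1$ within distance $2N_0h^{1/2}$ of $\supp\psi_1$, and put $W_*=\sum_{N>N_0}W_N$. The commutators with $D$ in (2.3) and (2.4) show that the term of frequency $\nu$ enters $W_N$ with a factor $\min\{1,\nu h^{1/2}/N\}^k$. Hence $W_N$, $N\le N_0$, has size
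$$\kappa_N:=N^{-4n}+\varepsilon h^{s/2-1}N^{-s}\lesssim N^{-2},\eqno{(2.6)}$$
and $W_*$ has size $\kappa_{N_0}\sim h^{2n}+\varepsilon h^{s-1}$. Set
$$U_N(t)=e^{-it(A_0+W_1+W_2+\dots+W_N)},\qquad V_1=U_1,\qquad V_N=U_N-U_{N/2}.$$
Let $K_N$ be the kernel of $\psi(hD)V_N(1)\psi(hD)$, and $K_*$ that of
$$-i\int_0^1\psi(hD)U_{N_0}(1-t)W_*U_{N_0}(t)\psi(hD)\,dt.$$
Let $d(x,y)$ be the Riemannian distance associated with $g_0$, and put $\gamma=\max\{n-3,\frac12\}$. In Section 4 we prove

\begin{Theorem} There are $\epsilon_N(x,y)\ge0$ with $\sum_N\epsilon_N(x,y)\le C$ such that, for $N\le N_0$,
$$|K_N(x,y)|\lesssim h^{-\frac{n+1}{2}}\kappa_NN^\gamma\min\Big\{\epsilon_N(x,y),\Big\langle\frac{1-d(x,y)}{hN^2}\Big\rangle^{-2}\Big\}.\eqno{(2.7)}$$
Moreover, $|K_*(x,y)|\lesssim h^{-\frac{n+1}{2}}\kappa_{N_0}N_0^\gamma$.
\end{Theorem}

{\it Proof of Theorem 1.1.} By Duhamel's formula, $\psi(hD)e^{-iA}\psi(hD)$ has kernel $\sum_{N\le N_0}K_N+K_*$, up to an operator with $L^{p'}\to L^p$ norm
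$$O(h^{-n\alpha}\kappa_{N_0}^2)=O\big(h^{-n\alpha}(\varepsilon h^s+h^{4n})\big).$$
Here we used $s\ge2$. By (2.6), $\max_{N\le N_0}\kappa_NN^\gamma\lesssim1+\varepsilon h^{s-\sigma}$. So the operator in (2.5) has $L^1\to L^\infty$ norm $O(h^{-\frac{n+1}2}+\varepsilon h^{s-n})$. Undoing the dilation gives (1.4).

The operator with kernel $K_N$ is $O(\kappa_N)$ on $L^2$. By interpolation it is $O(h^{-\frac{\alpha(n+1)}2}\kappa_NN^{\alpha\gamma})$ from $L^{p'}$ to $L^p$, and the same holds for $K_*$ with $N=N_0$. Under the condition stated for $p<\infty$ we have $\sum_{N\le N_0}\kappa_NN^{\alpha\gamma}\lesssim1$ and $s\ge\alpha\sigma$. This gives (1.1).
\eproof

{\it Proof of Theorem 1.2.} We return to the original variables. If $\widetilde\varphi=1$ near $\supp\varphi$, non-stationary phase gives, for $h\lambda\in\supp\varphi$,
$$e^{-ith\lambda^2}=(4\pi iht)^{-1/2}\int e^{i\tau^2/4ht}e^{-i\tau\lambda}\widetilde\varphi(\tau/2t)\,d\tau+O((h/t)^\infty).\eqno{(2.8)}$$
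Apply (2.5) and Theorem 2.1 at each time $\tau\sim t$. By (2.2) we may replace $d$ in (2.7) by the distance $d_g$ associated with $g$. The kernel of $\psi(hD)e^{-i\tau A}\psi(hD)$ is then bounded by a constant times
$$h^{-\frac{n+1}2}t^{-\sigma}\sum_{N\lesssim(t/h)^{1/2}}\big(N^{-4n}+(h/t)^{\frac s2-1}N^{-s}\big)N^{n-3}\Big\langle\frac{\tau-d_g(x,y)}{hN^2}\Big\rangle^{-2}+h^{s-n}+h^{-n}(h/t)^{2n}.$$
Integration in $\tau$ turns the bracket into $O(hN^2)$. As $s\ge\frac{n+1}2>2$, the integral over $\tau\sim t$ is $O((ht)^{-\sigma})$. Together with (2.1), (2.5) and (2.8), this proves (1.2).
\eproof

\section{Study of wave packets}

A {\it ray} is a trajectory $(z(t),\xi(t))$ of the Hamilton flow of $|\xi|_{g_0}$ with $|\xi(t)|_{g_0}=1$. Fix a ray, $T\le1$ and $(h/T)^{1/2}\le\theta\le1$. Put
$${\cal D}=\partial_t+iA_0,\qquad Y=\frac{z-z(t)}{\theta T},\qquad S=\frac{\xi(t)\cdot(z-z(t))}{\theta^2T},$$
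$$\|u\|_l=\|\langle Y\rangle^lu\|+\big\|\langle\theta^{-1}\dist(hD,{\cal I}\xi(t))\rangle^lu\big\|.$$
We call $m(t,z)$ a {\it packet} of scale $(T,\theta)$ if
$$\|S^jm\|_l+T\|S^j{\cal D}m\|_l\le C_{j,l}\quad\mbox{for all }j,l\ge0\mbox{ and }|t|\le2T.$$
So a packet has angular spread $\theta$, width $\theta T$ and thickness $\theta^2T$. Each estimate below uses only finitely many of the constants $C_{j,l}$.

\begin{lemma} (a) If $m$ is a packet, then so are
$$Sm,\quad Ym,\quad hDm,\quad\theta^{-1}(1-\psi_1(hD))m,\quad\theta^{-1}(hD-\xi(t)\Op(a))m,$$
and so is $m(t,z+hv)$, with constants growing polynomially in $v$. There is also a packet $\phi$, with $hD$-spectrum in $\supp\psi_1$, such that $\theta^{-1}(hD\phi-\xi(t)m)$ and $\theta^{-1}(\Op(a)\phi-m)$ are packets.

(b) Let $M\le N_0$ and $Mh^{1/2}\le\theta$. If $\|S^jf\|_l\le C_{j,l}$ at $t=0$ for all $j,l$, then $M^2V_M(t)f$ is a packet.
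\end{lemma}

{\it Proof.} A dilation reduces the lemma to $T=1$. It replaces $h$ by $h/T$ and $W_N$ by $TW_N$. It preserves the bounds on the derivatives of $g_0$ and the amount by which $W_N$ shifts $hD$.

Let $\Sigma_t=\{z(t)\}\times{\cal I}\xi(t)$ and $\varpi(X)=\langle\theta^{-1}\dist(X,\Sigma_t)\rangle$, $X\in{\bf R}^{2n}$. Let $e_X$ be the normalized Gaussian coherent states. The marginals of $h^{-n}|\langle u,e_X\rangle|^2$ are multiples of the position and momentum densities of $u$, mollified at the scale $h^{1/2}\le\theta$. Hence
$$\|u\|_l\sim h^{-n/2}\|\varpi^l\langle u,e_X\rangle\|_{L^2(dX)}.$$
We use two standard facts (see \cite{KT}). First, if $|\partial^\beta p|\le C_\beta h^{-|\beta|/2}\varpi^{l'}$ for all $\beta$, then
$$|\langle\Op(p)e_X,e_{X'}\rangle|\lesssim\varpi(X)^{l'}\langle h^{-1/2}(X'-X)\rangle^{-k}.$$
Second, since $a$ is real and $|\partial^\beta a|\lesssim h^{1-|\beta|/2}$ for $|\beta|\ge2$, its flow $\Phi_t$ is bi-Lipschitz and, for bounded $t$,
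$$|\langle e^{-itA_0}e_X,e_{X'}\rangle|\lesssim\langle h^{-1/2}(X'-\Phi_t(X))\rangle^{-k}.$$
By Schur's test, $\|\Op(p)u\|_l\lesssim\|u\|_{l+l'}$. Homogeneity gives $\Phi_t(\Sigma_\tau)=\Sigma_{\tau+t}$, so $e^{-itA_0}$ is bounded from $\|\cdot\|_l$ at time $\tau$ to $\|\cdot\|_l$ at time $\tau+t$.

Call $p$ {\it admissible} if every $(\xi(t)\cdot\partial_\xi)^jp$ satisfies the hypothesis of the first fact. Since
$$[S,\Op(p)]=ih\theta^{-2}\Op(\xi(t)\cdot\partial_\xi p),$$
the operator $\Op(p)$ then preserves the family of bounds $\|S^ju\|_l\le C_{j,l}$. For $j=0,1,2$, let ${\cal S}_j$ be the class of symbols with $|\partial_z^\beta\partial_\xi^{\beta'}p|\lesssim h^{-(|\beta|-j)_+/2}$, up to a factor polynomial in $z-z(t)$ and $\xi$. If $p\in{\cal S}_j$ vanishes to order $j$ on $\Sigma_t$, then $\theta^{-j}p$ is admissible. This follows from Taylor's formula, because $\theta\ge h^{1/2}$ and $\xi(t)\cdot\partial_\xi$ is tangent to $\Sigma_t$.

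We have $[{\cal D},S]=\theta^{-2}\Op(p_0)$ with
$$p_0=\dot\xi(t)\cdot(z-z(t))-1+\xi(t)\cdot\partial_\xi a(z,\xi)\in{\cal S}_2.$$
By Euler's identity and $\dot\xi=-\partial_z|\xi|_{g_0}$, both $p_0$ and $\nabla p_0$ vanish on $\Sigma_t$. So $\theta^{-2}p_0$ is admissible and $Sm$ is a packet.

Next let $p\in{\cal S}_2$ and $\partial_tp\in{\cal S}_1$. The Weyl calculus gives $[{\cal D},\Op(p)]=\Op(p_1+hp_2)$ with $p_1=\partial_tp+\{a,p\}\in{\cal S}_1$ and $p_2\in{\cal S}_0$. So $\Op(p)$ preserves packets. If $p$ vanishes on $\Sigma_t$ for all $t$, then so does $p_1$, and $\theta^{-1}\Op(p)$ preserves packets too. This covers the other functions listed in (a). For the last statement in (a), take $\phi=\psi_1(hD)|hD|_{g_0(z(t))}^{-1}m$ and note that
$$\Op(a)\phi-m=\Op\big(a-a(z(t),\xi)\big)\phi-(1-\psi_1(hD))m.$$

To prove (b), observe that for $N\le M$ the operators $\ad_S^jW_N$ have size $\kappa_N$ and shift $hD$ by at most $2\theta$. They are therefore $O(\kappa_N)$ in every norm $\|\cdot\|_l$. By (2.6) and Gronwall's inequality, $U_M$ is bounded in these norms. Commuting $S^j$ with the equation and using induction on $j$, we see that $U_M$ propagates the bounds on $\|S^ju\|_l$. So $U_M(t)f$ is a packet. For $M\ge2$ the function $u=V_M(t)f$ solves
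$$\big({\cal D}+i(W_1+\dots+W_M)\big)u=-iW_MU_{M/2}(t)f,\qquad u(0)=0,$$
and Duhamel's formula shows that $\kappa_M^{-1}u$ is a packet.
\eproof

\begin{lemma} Let $I$ be an interval with $|I|\le1$. Let $\phi$ have $hD$-spectrum in $\supp\psi_2$ and satisfy $\|\phi\|_{L^\infty(I;L^2)}+\|{\cal D}\phi\|_{L^1(I;L^2)}\le1$. If $r(z)$ is Lipschitz and $|\nabla r|_{g_0}=1$ a.e., then for every $\ell>0$
$$\big\|\langle(t-r)/\ell\rangle^{-1}(hD-\nabla r\,\Op(a))\phi\big\|_{L^2(I\times{\bf R}^n)}\lesssim\ell^{1/2}.\eqno{(3.1)}$$
\end{lemma}

{\it Proof.} Put $E=\Op(a)\phi$ and $H=hD\phi$. We have $\Op(a)^2\phi=hD\cdot g_0H+O_{L^2}(h)$. Hence $\partial_tH+\nabla E$ and $\partial_tE+\nabla\cdot g_0H$ are $O(1)$ in $L^1(I;L^2)$, and
$$\partial_t(|E|^2+|H|_{g_0}^2)+2\,{\rm Re}\,\nabla\cdot(\bar Eg_0H)=O(1)\quad\mbox{in }L^1(I\times{\bf R}^n).$$
Multiply by $\arctan((t-r)/\ell)$ and integrate by parts. The result is
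$$\iint\ell^{-1}\langle(t-r)/\ell\rangle^{-2}|H-E\nabla r|_{g_0}^2\,dz\,dt\lesssim1.$$
\eproof

\section{Proof of Theorem 2.1}

Fix $x$ and $y$. For $\omega,\omega'\in{\bf S}^{n-1}$, let $(z_\omega,\xi_\omega)$ be the ray with $z_\omega(0)=y$ and $\xi_\omega(0)\in{\bf R}_+\omega$. Let $(z'_{\omega'},\xi'_{\omega'})$ be the ray with $z'_{\omega'}(1)=x$ and $\xi'_{\omega'}(1)\in{\bf R}_+\omega'$. Put
$$r(z)=d(y,z),\qquad r'(z)=1-d(z,x),\qquad\vartheta=|\nabla r-\nabla r'|.$$
The fronts of the diverging and the converging wave are $\{r=t\}$ and $\{r'=t\}$, and $\vartheta$ measures the angle between them. The next lemma is proved in the appendix.

\begin{lemma} Let $t_0$ be small. For $0<t\le1$ and a.e. $z$,
$$|z_\omega(t)-z_{\widetilde\omega}(t)|\gtrsim t|\omega-\widetilde\omega|,\qquad|\nabla r(z)-\xi_\omega(t)|\lesssim|z-z_\omega(t)|/t,\eqno{(4.1)}$$
$$|r(z)-t|\lesssim|\xi_\omega(t)\cdot(z-z_\omega(t))|+|z-z_\omega(t)|^2/t.\eqno{(4.2)}$$
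The same holds for the primed objects, with the factors $t^{\pm1}$ replaced by $(1-t)^{\pm1}$. There are $\omega_0,\omega'_0$ such that, for $t\le1/2$,
$$|\omega-\omega_0|\lesssim\vartheta(z)+|z-z_\omega(t)|/t+|r'(z)-t|,\eqno{(4.3)}$$
$$|\omega'-\omega'_0|\lesssim t\vartheta(z)+|z-z'_{\omega'}(t)|+|r(z)-t|,\eqno{(4.4)}$$
and symmetrically for $t\ge1/2$. Finally, if $d(y,z)\le2$ and $d(z,x)\le2$, then
$$r(z)-r'(z)+1-d(x,y)\sim\vartheta(z)^2\min\{d(y,z),d(z,x)\}.\eqno{(4.5)}$$
\end{lemma}

Let $f=h^{n/2}\psi(hD)\delta_y$ and $f'=h^{n/2}\psi(hD)\delta_x$. For $2\le N\le N_0$ and $M,M'\le N$ put
$$w=M^2V_M(t)f,\qquad w'=M'^2V_{M'}(t-1)f',\qquad B=h^{-\sigma}\kappa_N^{-1}\Big|\int_0^1\langle W_Nw,w'\rangle dt\Big|.$$
Since $V_N(1)=-i\int_0^1U_N(1-t)W_NU_{N/2}(t)dt$, we have
$$|K_N(x,y)|\le h^{-\frac{n+1}2}\kappa_N\sum_{M,M'\le N}(MM')^{-2}B.\eqno{(4.6)}$$
Write $\Theta=Nh^{1/2}$, $M_+=\max\{M,M'\}$ and $M_-=\min\{M,M'\}$.

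Let $(T,\theta)$ be a scale with $Mh^{1/2}\le\theta\le\Theta$. Split $f$ by a partition of unity in $D/|D|$ into caps of radius $\theta$, centered at a $\theta$-net of directions $\omega$. On the Fourier side, $Y$ and $S$ act on the cut-offs at a cost $O(h/\theta^2T)=O(1)$. So each piece is $\theta^\sigma$ times a function as in Lemma 3.1(b), and
$$w=\theta^\sigma\sum_\omega m_\omega,\quad|t|\le2T,\eqno{(4.7)}$$
where $m_\omega$ is a packet of scale $(T,\theta)$ along $(z_\omega,\xi_\omega)$. For $T\le t\le\min\{2T,1\}$, (4.1) and (4.2) give
$$\sum_\omega\langle Y_\omega\rangle^{-n}\lesssim1,\qquad|\nabla r-\xi_\omega|\lesssim\theta|Y_\omega|,\qquad\rho:=\Big\langle\frac{t-r}{\theta^2T}\Big\rangle\lesssim\langle S_\omega\rangle\langle Y_\omega\rangle^2.\eqno{(4.8)}$$
For $L\ge2$ define $w_L$ by applying to $f$ a smooth cut-off in $D/|D|$, equal to $1$ within distance $L\Theta$ of $\omega_0$ and to $0$ beyond $2L\Theta$. Then $w_L$ has the form (4.7) with $|\omega-\omega_0|\lesssim L\Theta$, and $w-w_L$ has this form with $|\omega-\omega_0|\gtrsim L\Theta$. The same applies to $w'$. Let $B_L$ be $B$ with $w_L,w'_L$ in place of $w,w'$.

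\begin{lemma} There is $L_0$ such that for $L\ge L_0$
$$B\le B_L+CN^{2\sigma}(M_+/LN)^k.\eqno{(4.9)}$$
If $|1-d(x,y)|\ge L^2\Theta^2$, the term $B_L$ can be omitted.
\end{lemma}

{\it Proof.} Decompose both waves into packets of scale $(1,\theta)$, $\theta=M_+h^{1/2}$. For a pair of packets $m,m'$ and a time $t$, put
$$\varrho=|z_\omega-z'_{\omega'}|+|\xi_\omega-\xi'_{\omega'}|+|\xi_\omega\cdot(z_\omega-z'_{\omega'})|^{1/2}.$$
We claim that
$$|\omega-\omega_0|+|\omega'-\omega_0'|+|1-d(x,y)|^{1/2}\lesssim\varrho.\eqno{(4.10)}$$
This is clear if $\varrho\gtrsim1$. Otherwise we may assume $t\le1/2$ and apply Lemma 4.1 at $z=z_\omega(t)$. There $r=t$, $\vartheta\lesssim\varrho$ and $|r'-t|\lesssim\varrho^2$, so (4.3)--(4.5) give (4.10).

Now let $\varrho\gg\Theta$. If the segments ${\cal I}\xi_\omega$ and ${\cal I}\xi'_{\omega'}$ are at distance $\gtrsim\varrho$, we use the frequency weights and the fact that $W_N$ shifts $hD$ by at most $2\Theta$. If not, the first or the third term in $\varrho$ is $\gtrsim\varrho$. Then $\varrho/\theta\lesssim\langle S\rangle\langle Y\rangle\langle S'\rangle\langle Y'\rangle$ everywhere, and we use the spatial weights. In both cases
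$$|\langle W_Nm,m'\rangle|\lesssim\kappa_N(\theta/\varrho)^{k+2n}.$$
Multiplying by $\theta^{2\sigma}$ and summing over the pairs for which the left side of (4.10) is $\gtrsim L\Theta$ proves the lemma.
\eproof

The same argument with $N=1$ and the identity in place of $W_N$ applies to
$$K_1(x,y)=h^{-n}\langle U_1(1/2)f,U_1(-1/2)f'\rangle.$$
It gives (2.7) for $N=1$, with $\epsilon_1=1$. The main estimate is the following.

\begin{prop} There are numbers $\epsilon_{N,M,M'}\ge0$, depending on $x,y$, such that
$$B_{L_0}\lesssim N^\gamma\epsilon_{N,M,M'}+N^{\gamma+2}(M_+/N)^{5/2},\qquad\sum_N\epsilon_{N,M,M'}\lesssim(MM')^{3/2}.\eqno{(4.11)}$$
For $N=N_0$, the same bound holds for $B$ with $W_N$ replaced by $W_*$.
\end{prop}

{\it Proof.} Let $W$ have size $\kappa$ and put $\Lambda=(1+h^2D^2)^n$. The kernel of $\Lambda^{-1}W\Lambda^{-1}$ is $O(\kappa h^{-n}\langle(z-z')/h\rangle^{-k})$, so
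$$|\langle Wu,u'\rangle|\lesssim\kappa\iint\langle v\rangle^{-k}|\Lambda u(z+hv)||\Lambda u'(z)|\,dz\,dv.$$
By Lemma 3.1(a), it suffices to bound $h^{-\sigma}\iint|u||u'|\,dz\,dt$, where $u,u'$ have the same packet decompositions as $w_{L_0},w'_{L_0}$. This also covers the last assertion, since $\Theta\sim1$ when $N=N_0$. By symmetry we consider only $t\le1/2$. We decompose $u'$ at the scale $(1,\theta')$, $\theta'=M'h^{1/2}$. Then (4.8) holds for the primed objects, with $\rho'=\langle(t-r')/\theta'^2\rangle$.

For $t\le N^{-2}$, $u$ is $\Theta^\sigma$ times a sum of $O(1)$ packets of scale $(N^{-2},\Theta)$. Their width is at most $\theta'$, so the first bound in (4.8) for $u'$ gives $\int|u||u'|dz\lesssim\Theta^\sigma\theta'^\sigma$. These times contribute $O(N^{\sigma-2}M'^\sigma)=O(N^\gamma(M'/N)^{1/2})$, which is of the required form.

Next let $T\le t\le2T$, where $N^{-2}\le T\le1/4$. Decompose $u$ at the scale $(T,\theta)$ with
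$$\theta=h^{1/2}\max\{M,T^{-1/2}\}.$$
Let $J_0$ be the least power of $2$ with $J_0\ge\max\{M_+,T^{-1/2}\}$. Split $[T,2T]\times{\bf R}^n$ into the sets
$$\Omega_{J_0}=\{\vartheta\le J_0h^{1/2}\},\qquad\Omega_J=\{Jh^{1/2}/2<\vartheta\le Jh^{1/2}\},\quad J_0<J\lesssim h^{-1/2}.$$
Fix $J$ and write $\beta=Jh^{1/2}$.

{\it Step 1: counting the packets.} By (4.3) and (4.4), on $\Omega_J$ we have
$$|\omega-\omega_0|\lesssim\beta\langle Y_\omega\rangle\rho',\qquad|\omega'-\omega_0'|\lesssim(T\beta+\theta')\langle Y'_{\omega'}\rangle\rho.$$
Put
$$c_\omega=\theta^{2\sigma}\Big\langle\frac{\omega-\omega_0}{\beta}\Big\rangle^{-n},\qquad c'_{\omega'}=\theta'^{2\sigma}\Big\langle\frac{\omega'-\omega'_0}{T\beta+\theta'}\Big\rangle^{-n}.$$
By (4.8) and the Cauchy--Schwarz inequality, on $\Omega_J$
$$|u||u'|\lesssim(\rho\rho')^{-2}\Big(\sum c_\omega|\widetilde m_\omega|^2\Big)^{1/2}\Big(\sum c'_{\omega'}|\widetilde m'_{\omega'}|^2\Big)^{1/2}.\eqno{(4.12)}$$
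Here $\widetilde m=(1+S^2+|Y|^2)^lm$, with $l$ large, is again a packet. The sums involve only directions within $O(\Theta)$ of $\omega_0$ and $\omega_0'$. Since $\gamma+2=\max\{2\sigma,5/2\}$,
$$h^{-\sigma}\Big(\sum c_\omega\sum c'_{\omega'}\Big)^{1/2}\lesssim\min\{J,N\}^\sigma\min\{JT+M',N\}^\sigma\lesssim N^{\gamma+2}\chi(J/N)(T+M'/J)^{1/2},$$
where $\chi(\lambda)=\min\{\lambda^{5/2},\lambda^{1/2}\}$.

{\it Step 2: the flux.} Let $m$ be a packet of scale $(T,\theta)$ along an unprimed ray. By Lemma 3.1(a) and (4.8),
$$\vartheta|m|\lesssim|(hD-\nabla r'\,\Op(a))\phi|+\theta\sum|m_i|,$$
with finitely many packets $m_i$. If $J>J_0$, Lemma 3.2 gives
$$\|m/\rho'\|_{L^2(\Omega_J)}\lesssim\theta'/\beta+(\theta/\beta)\sum\|m_i/\rho'\|_{L^2(\Omega_J)}.$$
We apply this inequality again to each $m_i$, and then use the trivial bound $T^{1/2}$. Since $J\ge T^{-1/2}$, we obtain
$$\|m/\rho'\|_{L^2(\Omega_J)}\lesssim\theta'/\beta+T^{1/2}(\theta/\beta)^2\lesssim M'/J+T^{1/2}(M/J)^2.$$
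In the same way, since $\theta^2T\le M^2h$,
$$\|m'/\rho\|_{L^2(\Omega_J)}\lesssim M/J+T^{1/2}(M'/J)^2.$$
Therefore
$$\|m/\rho'\|_{L^2(\Omega_J)}\|m'/\rho\|_{L^2(\Omega_J)}\lesssim MM'J^{-2}+T^{1/2}(M_+/J)^3.\eqno{(4.13)}$$
This also holds for $J=J_0$, because the left side is always $O(T)$.

{\it Step 3: few angles occur at a given time.} Let $\eta_{T,J}=\sup_{\Omega_J}(\rho\rho')^{-1}$, which does not depend on $N$. We claim that
$$\sum_J\eta_{T,J}\lesssim\log(2M_+).\eqno{(4.14)}$$
Let $J>J_0$. Note that $hM_+^2\rho\rho'\gtrsim|r-t|+|r'-t|$. If the right side is $\gtrsim T$, it is $\gtrsim TJ^2h$. If not, (4.5) gives $r-r'+1-d(x,y)\sim TJ^2h$, so $|r-r'|\gtrsim TJ^2h$ unless $TJ^2h\sim1-d(x,y)$. Thus $\eta_{T,J}\lesssim\min\{1,M_+^2/TJ^2\}$ for all but $O(1)$ values of $J$. As $TJ^2\ge1$, (4.14) follows.

Combining (4.12) and (4.13), we get
$$h^{-\sigma}\iint_{\Omega_J}|u||u'|\lesssim N^{\gamma+2}\chi(J/N)(T+M'/J)^{1/2}\,\eta_{T,J}\Big(\frac{MM'}{J^2}+T^{1/2}\frac{M_+^3}{J^3}\Big).$$
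The second term sums over $T$ and $J\ge M_+$ to $O(N^{\gamma+2}(M_+/N)^{5/2})$. The first one sums to at most $N^\gamma$ times
$$MM'\sum_T\sum_{J\ge J_0}\min\{J/N,N/J\}^{1/2}\big(T^{1/2}\eta_{T,J}+(M'/J)^{1/2}\big).$$
For each $J$ there are $O(\log 2J)$ values of $T$. By (4.14), the sum of the last expression over $N$ is $O(MM'(\log2M_++M'^{1/2}))$. This proves (4.11).
\eproof

When $M_+\sim N$, the last terms in (4.9) and (4.11) give no summability in $N$. We improve them by using the fact that $W_N$ does not depend on time.

\begin{prop} For $L\ge2$ we have $B_L\lesssim(LN)^{2\sigma}M_-/N$.
\end{prop}

{\it Proof.} By symmetry let $M\le M'$. Put $R=(L\Theta)^\sigma$. By Duhamel's formula, $w_L$, $w_L'$ and ${\cal D}w'_L$ are $O(R)$ in $L^2$. So the times $t\le N^{-2}$ are harmless.

Let $N^{-2}\le T\le1/2$. On $[T,2T]$ write $w_L=\theta^\sigma\sum m_\omega$ with $\theta=h^{1/2}\max\{M,T^{-1/2}\}$. By (4.8), any sum of packets of this form is $O(R)$ in $L^2$. This remains true with a factor $\kappa_N$ if we apply to each packet an operator of size $\kappa_N$, followed by a function bounded by a polynomial in $S_\omega,Y_\omega$. It suffices to prove that
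$$\Big|\int_T^{2T}\langle W_Nw_L,w_L'\rangle dt\Big|\lesssim\kappa_NR^2T\theta/\Theta,\eqno{(4.23)}$$
because $\sum_TT\theta/\Theta\lesssim M/N$. We may replace $w'_L$ by $\phi=\psi_2(hD)w'_L$. Indeed, $(1-\psi_2(hD))W_N\psi_1(hD)=0$, while $(1-\psi_1(hD))w_L=O(\theta R)$. We still have $\|\phi\|+\|{\cal D}\phi\|\lesssim R$.

Since $W_N$ shifts $hD$ by an amount comparable to $\Theta$, averaging over translations gives $W_N=\Theta^{-1}\sum_j[hD_j,W^j]$ with $W^j$ of size $\kappa_N$. Drop the index $j$ and put $Z_\omega=hD-\xi_\omega(t)\Op(a)$. Then
$$\langle[hD,W]m_\omega,\phi\rangle=\langle Wm_\omega,Z_\omega\phi\rangle-\langle WZ_\omega m_\omega,\phi\rangle+h\xi_\omega\langle[A_0,W]m_\omega,\phi\rangle.$$
Multiply by $\theta^\sigma$, sum over $\omega$ and integrate in $t$. Each of the three terms is then $O(\kappa_NR^2T\theta)$.

For the second term this follows from Lemma 3.1(a). For the third, we integrate by parts in $t$, using $h\le T\theta$ and
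$$i\langle[A_0,W]m,\phi\rangle=\partial_t\langle Wm,\phi\rangle-\langle W{\cal D}m,\phi\rangle-\langle Wm,{\cal D}\phi\rangle.$$
For the first, write
$$Z_\omega\phi=(hD-\nabla r\,\Op(a))\phi+(\nabla r-\xi_\omega)\Op(a)\phi.$$
The last piece is handled by (4.8). The other is bounded using $\|\rho Ww_L\|_{L^2([T,2T]\times{\bf R}^n)}\lesssim\kappa_NRT^{1/2}$ and Lemma 3.2 with $\ell=\theta^2T$.
\eproof

We can now finish the proof of Theorem 2.1. Take $L=L_0N^{1/4\sigma}$ in Lemma 4.2 and Proposition 4.4. This gives $B\lesssim N^{\gamma+2}M_-N^{-1/2}$. Together with (4.9) for $L=L_0$ and (4.11),
$$B\lesssim N^\gamma\epsilon_{N,M,M'}+N^{\gamma+2}\min\{(M_+/N)^{5/2},M_-N^{-1/2}\}.$$
The minimum is at most $(M_+/N)^{9/4}M_-^{1/10}N^{-1/20}$. So (4.6) yields the first bound in (2.7) with
$$\epsilon_N=\sum_{M,M'\le N}(MM')^{-2}\epsilon_{N,M,M'}+N^{-1/20},$$
and $\sum_N\epsilon_N\lesssim1$ by (4.11). The second bound in (2.7) follows from the first unless $L^2:=|1-d(x,y)|/\Theta^2\ge L_0^2$. In that case it follows from (4.6) and the last part of Lemma 4.2 with $k=4$. The bound on $K_*$ follows from the last part of Proposition 4.3, since
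$$\sum_{M,M'\le N_0}(MM')^{-2}(M_+/N_0)^{5/2}\lesssim N_0^{-2}.$$
\eproof

\section{Proof of Theorem 1.3}

Choose a real $\chi\in C_0^\infty((0,+\infty))$ such that $\Gamma(\lambda)=\lambda^{n+1}\chi(\lambda)\varphi(\lambda)$ has non-zero integral. Fix small $t,\eta>0$. With $r=|z|$ and $h\le t$, let
$$q=\eta h^s\chi(r/t)\cos(r^2/ht).$$
Then $\|q\|_{{\cal C}^s}\lesssim\eta$. Here $\mu=(1+q)^{n/2}$ and $g=(1+q)^{-1}$. In what follows $h\to0$ with $t$ fixed.

Let $f=h^{n/2}\widetilde\varphi(h|D|)\delta_0$, with $\widetilde\varphi$ real and equal to $1$ near $\supp\varphi$. For $\tau/2t\in\supp\widetilde\varphi$ and $0\le t'\le\tau$, put
$$u=e^{-it'\sqrt G}\varphi(h\sqrt G)f,\qquad u_0=e^{-it'|D|}\varphi(h|D|)f,\qquad v=e^{-i(t'-\tau)|D|}f.$$
Since $G=-\Delta$ near $0$, finite speed of propagation shows that $\varphi_1(h\sqrt G)f=\varphi_1(h|D|)f+O(h^\infty)$ in $H^1$ for every $\varphi_1\in C_0^\infty((0,+\infty))$. So $u$ and $u_0$ have the same Cauchy data up to $O(h^\infty)$, and the energy inequality gives
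$$\|\nabla_{t',z}(u-u_0)\|\lesssim\eta h^{s-2}.\eqno{(5.1)}$$
Dots denote derivatives in $t'$. We have
$$\partial_{t'}\big(\langle\mu\dot u,v\rangle-\langle u,\dot v\rangle\big)=\langle(\mu-1)\dot u,\dot v\rangle-\langle(\mu g-1)\nabla u,\nabla v\rangle.$$
The differentiated expression is $O(h^\infty)$ at $t'=0$. At $t'=\tau$ it equals $-2i\langle u(\tau),|D|f\rangle+O(h^\infty)$. Using (5.1) and $s\ge2$, we get
$$-2i\langle u(\tau),|D|f\rangle=\int_0^\tau\Big(\frac n2\langle q\dot u_0,\dot v\rangle-\frac{n-2}{2}\langle q\nabla u_0,\nabla v\rangle\Big)dt'+O(\eta^2h^{s-1}).\eqno{(5.2)}$$
On $\supp q$, stationary phase on the sphere gives
$$u_0=c_nh^{-1/2}r^{-\sigma}\Big(\int e^{i\lambda(r-t')/h}\lambda^\sigma\varphi(\lambda)d\lambda+O\big(h\langle(r-t')/h\rangle^{-k}\big)\Big),\qquad c_n\neq0.$$
The same formula holds for $\bar v$ with $\tau-t'$ and $\widetilde\varphi$ in place of $t'$ and $\varphi$, and both may be differentiated. To leading order, $\nabla u_0\cdot\nabla\bar v=-\dot u_0\dot{\bar v}$. After integration in $t'$, the leading term in (5.2) is therefore a non-zero constant times
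$$h^{-2}\iint q(r)e^{i\lambda(2r-\tau)/h}\lambda^{n+1}\varphi(\lambda)\,d\lambda\,dr.$$
Substitute $2r=\tau+h\zeta$, so that $r^2/ht=\tau^2/4ht+\zeta\tau/2t+h\zeta^2/4t$. Fourier inversion gives, uniformly in $\tau$,
$$\langle u(\tau),|D|f\rangle=c'_n\eta h^{s-1}\Big(e^{-i\tau^2/4ht}\,\Gamma(\tau/2t)+O(\eta)+o(1)\Big),\qquad c_n'\neq0.\eqno{(5.3)}$$
We have $\|f\|_{L^1}\||D|f\|_{L^1}\lesssim h^{n-1}$. Choosing $\tau$ with $|\Gamma(\tau/2t)|$ maximal gives the first lower bound of the theorem for small $\eta$ and $h$. Inserting (5.3) in (2.8), where the two quadratic phases cancel, gives the second.

To obtain a single metric, let $t_j=2^{-j}$ and choose disjoint balls of radii $Ct_j$, $C$ large, in a bounded set. Center in the $j$th ball the above function $q$ with $t=t_j$ and $h=h_j$. The sum has ${\cal C}^s$ norm $O(\eta)$. The free waves $u_0,v$ used for the $j$th ball are $O(h_j^\infty)$ outside it. So (5.1)--(5.3) remain valid, uniformly in the choice of the other $h_i$. It suffices to take each $h_j$ small enough.
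\eproof

\section*{Appendix A}

{\it Proof of Lemma 4.1.} The metric associated with $g_0$ is smooth, and $|\nabla g_0|+|\nabla^2g_0|\lesssim t_0$. For small $t_0$, the linearized geodesic equation shows that the differential of each exponential map is close to the identity on the ball of radius $100$. So these maps are uniformly bi-Lipschitz there, and the injectivity radius is at least $100$. The curvature is $O(t_0)$, and the Hessian comparison theorem gives $|\nabla^2r|\lesssim1/r$ for $r\le10$. This proves (4.1) and (4.2), as the bounds involving $z$ are trivial when $|z-z_\omega(t)|\gtrsim t$.

Let $\omega(z)$ be the initial codirection of the geodesic from $y$ to $z$. Then $|\omega(z)-\omega(\widetilde z)|\lesssim|z-\widetilde z|/r(z)$ in the ball $r\le10$. Put $\omega_0=\omega(x)$, choosing it arbitrarily if $x=y$ or $r(x)>10$. Define $\omega'(z)$ and $\omega_0'$ symmetrically. In proving (4.3) and (4.4) we may assume that the right side is small. Then $d_1=d(y,z)$ and $d_2=d(z,x)$ are at most $2$, and $d_2\sim1$.

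Prolong the geodesic from $y$ to $z$ by the length $d_2$. It ends within $O(\vartheta d_2)$ of $x$. This and the symmetric argument give
$$|\omega(z)-\omega_0|\lesssim\frac{\vartheta d_2}{d_1+d_2},\qquad|\omega'(z)-\omega'_0|\lesssim\frac{\vartheta d_1}{d_1+d_2}.$$
Since $\omega=\omega(z_\omega(t))$, $\omega'=\omega'(z'_{\omega'}(t))$ and $d_1\le t+|r(z)-t|$, we obtain (4.3) and (4.4).

Finally, the left side of (4.5) is $d_1+d_2-d(x,y)$, and $\vartheta$ is comparable to the exterior angle at $z$ of the triangle $yzx$. In small constant curvature of either sign, (4.5) follows from the law of cosines. The general case follows from the upper and lower hinge comparison theorems.
\eproof

\end{document}
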